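# Every countable group embeds in a simple group of type $FP_\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable group embeds in a simple group of type $FP_\infty$, and that for finitely generated groups the embedding can be chosen quasi-isometric. We also prove that every finitely generated group is a quasi-retract of a simple group with the same properties $FP_n(R)$, and we determine when the properties $F_n$ can be matched as well. This answers two questions of Llosa Isenrich, Schesler and Wu.

## 1. Introduction

### Known results

Hall [Ha] proved that every countable group embeds in a finitely generated simple group. Leary [L] proved that every countable group embeds in a group of type $FP_2$. Llosa Isenrich, Schesler and Wu asked whether both conclusions can be achieved at once.

> **Question 1** [LSW, Question 1.12]. Does every countable group embed in a simple group of type $FP_2$?

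This is the homological counterpart of the Boone–Higman conjecture. The strongest previous results we know of are the following.

* Bartholdi and Mikhailov [BM] embed every countable group in a group of type $FP_n$ and, using an argument of OpenAI [O3], in a group of type $FP_\infty$. These theorems do not address simplicity.
* OpenAI [O1, O2] proved the Boone–Higman conjecture, and embedded every finitely generated group *with solvable word problem* in a simple group of type $F_\infty$. The hypothesis is necessary, because finitely presented simple groups have solvable word problem [BH].
* The first infinitely presented simple groups of type $FP_\infty$ were constructed in [LSW]. That paper shows that every finitely generated subgroup of $GL_n(\mathbb Q)$ is a quasi-retract of a simple group with the same finiteness properties.

Here a finitely generated subgroup $H$ of a finitely generated group $\Lambda$ is a *quasi-retract* if there is a Lipschitz map $\Lambda\to H$, for the word metrics, that is the identity on $H$. Two groups have *the same finiteness properties* if they satisfy the same conditions among $F_n$ and $FP_n(R)$, for $n\le\infty$ and $R$ a nonzero commutative ring. We write $FP_n$ for $FP_n(\mathbb Z)$.

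> **Question 2** [LSW, Question 1.10]. Is every finitely generated subgroup of $GL_n(\mathbb C)$ a quasi-retract of a simple group with the same finiteness properties?

### New results

**Theorem A.** *Every countable group $H$ embeds in a simple group of type $FP_\infty$. If $H$ is finitely generated, the embedding can be chosen quasi-isometric.*

This answers Question 1 in every degree, and it strengthens the embedding theorems for countable groups in [Ha], [L] and [BM].

There are $2^{\aleph_0}$ finitely generated groups [N], and a countable group contains only countably many of them. So Theorem A has the following consequence.

**Corollary.** *There are $2^{\aleph_0}$ isomorphism classes of simple groups of type $FP_\infty$. In particular, there are simple groups of type $FP_\infty$ with unsolvable word problem.*

**Theorem B.** *Let $H$ be a finitely generated group.*

1. *$H$ is a quasi-retract of a finitely generated simple group $\Lambda$ such that, for all $n$ and $R$, the group $\Lambda$ is of type $FP_n(R)$ if and only if $H$ is.*
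2. *$H$ is a quasi-retract of a simple group with the same finiteness properties if and only if $H$ has solvable word problem or is not finitely presented.*

Finitely generated linear groups have solvable word problem [R], so part 2 answers Question 2. Part 2 uses a theorem from the preprint [O2]. All our other results depend only on published work.

The main step is a theorem about permutation groups. Write $\operatorname{FSym}(S)$ for the group of finitely supported permutations of a set $S$.

**Theorem C.** *For every finitely generated group $H$ there are a countably infinite set $S$ and a group $E$, with $\operatorname{FSym}(S)\le E\le\operatorname{Sym}(S)$, such that:*

1. *$E$ is of type $FP_\infty$ and maps onto $\mathbb Z$;*
2. *$H$ embeds quasi-isometrically as a subgroup of $E$;*
3. *the pointwise stabilizer in $E$ of every finite subset of $S$ is isomorphic to $E$.*

### Method and credit

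Leary [L] used the fact that, for homological finiteness, relations need only be redundant in homology, and this removes the computability restriction from Higman's embedding theorem. We remove the corresponding restriction from the Boone–Higman problem.

Leary's homological rope trick [L, Lemma 2.2] uses two copies of a free group that agree on a set of relators. A stable letter centralizes one copy and multiplies the other by a homomorphism $\phi$. The relations in the image of $\phi$ then become redundant. The resulting HNN extension is generally not of type $FP_3$ [FZ]. Similar relations, which we call rope relations, appear in Section 4.2 inside a permutation group, where the two copies agree only homologically.

We use the following ideas of others.

* Commuting products of homomorphisms act additively on cycles, and this improves the finiteness properties of ascending HNN extensions. This is due to [BM, O2, O3] and goes back to the mitotic groups of [BDH].
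* A class can be killed by both $2$ and $3$ using $3\times3$ matrices over $\mathbb F_2$ and $\mathbb F_3$. This appears in [O2, Section 2].
* As in [O2], we pass from a highly transitive action to a simple group by the construction of Belk and Zaremsky [BZ].

We prove the versions of the first two that we need. The main new ingredient is Lemma 3.1, which produces a finitely generated permutation group closed under certain endomorphisms of the symmetric group. The self-reference in [O2] requires a word-problem algorithm and Kleene's recursion theorem. Ours works for every input group, and it also controls distortion.

Groups act on the left, and $0\in\mathbb N$. If $X\subseteq X'$, we regard $\operatorname{Sym}(X)$ as a subgroup of $\operatorname{Sym}(X')$. For an injection $e\colon X\to X'$ and $g\in\operatorname{Sym}(X)$, we write $e_*g$ for the permutation equal to $ege^{-1}$ on $e(X)$ and to the identity elsewhere.

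## 2. Negligible homomorphisms

If $\alpha,\beta\colon K\to L$ are homomorphisms whose images commute elementwise, then their pointwise product $\alpha\cdot\beta$ is a homomorphism. Let $\mathcal D(K,L)$ be the abelian group with a generator $[\alpha]$ for each homomorphism $\alpha\colon K\to L$, and a relation
$$[\alpha\cdot\beta]=[\alpha]+[\beta]$$
for each such pair. The group $L$ acts on $\mathcal D(K,L)$ by conjugating homomorphisms.

Call $\alpha$ *negligible* if $[\alpha]=0$. Precomposition with any homomorphism $K'\to K$ respects the defining relations, so it preserves negligibility.

**Lemma 2.1.** *Let $K\le L\le E$, and let $M=\prod_I\mathbb ZE$ for some set $I$. Suppose that $K$ is of type $FP_n$, where $n\ge1$, and that the inclusion $K\to L$ is negligible. Then $H_n(K;M)\to H_n(L;M)$ is zero.*

*Proof.* Choose a free $\mathbb ZK$-resolution $P\to\mathbb Z$, with augmentation $\varepsilon$, such that $P_0=\mathbb ZK$ and $P_i$ is finitely generated for $i\le n$. Choose a free $\mathbb ZL$-resolution $Q\to\mathbb Z$. Let $C\subseteq P_n$ and $C'\subseteq Q_n$ be the modules of cycles.

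Call an additive map $C\to C'$ *small* if its image lies in a finitely generated $\mathbb ZL$-submodule of $C'$. The small maps form a subgroup of $\operatorname{Hom}_{\mathbb Z}(C,C')$.

A *lift* of $\alpha\colon K\to L$ is an augmentation-preserving, $\alpha$-equivariant chain map $P\to Q$. Lifts exist, and any two are related by an $\alpha$-equivariant chain homotopy $T$. Their difference on $C$ is $\partial T$, which is small because $P_n$ is finitely generated. So $\alpha$ determines a class $\langle\alpha\rangle$ of maps $C\to C'$ modulo small maps.

We claim that $\langle\alpha\cdot\beta\rangle=\langle\alpha\rangle+\langle\beta\rangle$ when the images commute. The complex $P\otimes P$ is a free resolution for $K\times K$. Choose augmentation-preserving chain maps
$$\Delta\colon P\to P\otimes P,\qquad \mu\colon P\otimes P\to Q,$$
equivariant for the diagonal and for $(k,k')\mapsto\alpha(k)\beta(k')$ respectively. Put $p_1=(1\otimes\varepsilon)\Delta$, $p_2=(\varepsilon\otimes1)\Delta$ and $v=1\in P_0$. Then
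$$\mu\Delta,\qquad x\mapsto\mu(p_1x\otimes v),\qquad x\mapsto\mu(v\otimes p_2x)$$
are lifts of $\alpha\cdot\beta$, $\alpha$ and $\beta$.

Let $P'$ be the subcomplex of $P$ in degrees at most $n$. Its homology is $\mathbb Z$ in degree $0$, the free abelian group $C$ in degree $n$, and zero otherwise. By the Künneth formula,
$$(1\otimes\varepsilon,\ \varepsilon\otimes1)\colon H_n(P'\otimes P')\to C\oplus C$$
is an isomorphism. For $z\in C$, the element
$$w=\Delta z-p_1z\otimes v-v\otimes p_2z$$
is an $n$-cycle of $P'\otimes P'$ killed by both maps. Hence $w\in\partial(P'\otimes P')_{n+1}$. The module $(P'\otimes P')_{n+1}$ is finitely generated over $\mathbb Z[K\times K]$. So $\mu(w)$ lies in a finitely generated submodule of $C'$ that does not depend on $z$. This proves the claim.

Thus $[\alpha]\mapsto\langle\alpha\rangle$ is well defined on $\mathcal D(K,L)$, and a lift $f$ of the inclusion is small on $C$. Choose a finitely generated free direct summand $Q'$ of $Q_{n+1}$ with $f(C)\subseteq\partial Q'$.

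Tensoring with a finitely generated free module commutes with products, and $\mathbb ZE$ is free over $\mathbb ZK$. So an $n$-cycle $z$ of $M\otimes_KP$ is a family $(z_i)_{i\in I}$ with $z_i\in\mathbb ZE\otimes_KC$. Choose $y_i\in\mathbb ZE\otimes_LQ'$ with $\partial y_i=(1\otimes f)z_i$. The family $y=(y_i)$ is an element of $M\otimes_LQ'$. Since $Q_n$ is free, the map $M\otimes_LQ_n\to\prod_I(\mathbb ZE\otimes_LQ_n)$ is injective. Therefore $\partial y=(1\otimes f)z$. ∎

We use the Bieri–Eckmann criterion [BE]: a finitely generated group $E$ is of type $FP_{n+1}$ if and only if $H_q(E;\prod_I\mathbb ZE)=0$ for all sets $I$ and all $1\le q\le n$.

**Proposition 2.2.** *Let $\iota$ be an injective endomorphism of a finitely generated group $\Gamma$, and let*
$$E=\langle\Gamma,t\mid t\gamma t^{-1}=\iota(\gamma)\ \ (\gamma\in\Gamma)\rangle .$$
*Suppose that $\iota$ is negligible and extends to an injective homomorphism $\kappa\colon E\to\Gamma$. Then $E$ is of type $FP_\infty$.*

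*Proof.* Put $K=\iota\kappa(E)$. Then $K\cong E$ and
$$t^2\Gamma t^{-2}\le K\le\Gamma .$$
The inclusion $K\to\Gamma$ equals $\iota\circ(\iota^{-1}|_K)$, so it is negligible.

The group $E$ is of type $FP_1$. Suppose it is of type $FP_n$, and let $M=\prod_I\mathbb ZE$. Then $K$ is also of type $FP_n$. By Lemma 2.1, the map
$$H_q(t^2\Gamma t^{-2};M)\to H_q(\Gamma;M)\tag{1}$$
is zero for $1\le q\le n$.

The Bass–Serre tree gives an exact sequence
$$0\to\mathbb Z[E/\Gamma]\xrightarrow{1-\tau}\mathbb Z[E/\Gamma]\to\mathbb Z\to0,\qquad\tau(g\Gamma)=gt^{-1}\Gamma .$$
Put $T_q=\operatorname{Tor}^{\mathbb ZE}_q(M,\mathbb Z[E/\Gamma])$. The map $\tau^2$ is the composite of the isomorphism
$$\mathbb Z[E/\Gamma]\to\mathbb Z[E/t^2\Gamma t^{-2}],\qquad g\Gamma\mapsto g\Gamma t^{-2},$$
with the natural projection to $\mathbb Z[E/\Gamma]$. By Shapiro's lemma, this projection induces (1). So $\tau^2=0$ on $T_q$, and $1-\tau$ is bijective on $T_q$, for $1\le q\le n$.

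Since $\Gamma$ is finitely generated, $\mathbb Z[E/\Gamma]$ is a finitely presented module. Hence $T_0=\prod_I\mathbb Z[E/\Gamma]$, and $1-\tau$ is injective on $T_0$. The exact sequences
$$T_q\xrightarrow{1-\tau}T_q\to H_q(E;M)\to T_{q-1}\xrightarrow{1-\tau}T_{q-1}$$
now give $H_q(E;M)=0$ for $1\le q\le n$. So $E$ is of type $FP_{n+1}$, and the result follows by induction. ∎

## 3. A permutation group containing its own linearizations

Fix a finitely generated group $H$ with word length $|\cdot|$. Put
$$A=H\times\mathbb Z\times\mathbb Z,\qquad A_m=H\times\mathbb Z\times\{m\},\qquad\ell(h,k,m)=|h| .$$
The function $\ell$ serves only to control distortion. It takes each of its values infinitely often on each $A_m$. Hence:

$(*)$ *Every countable set equipped with a function $\ell$ taking values in $\ell(A)$ has an $\ell$-preserving injection into each $A_m$.*

For a set $X$, define
$$Y_1(X)=X,\qquad Y_p(X)=\mathbb F_p[X\times\mathbb N]^3\quad(p=2,3),$$
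where $\mathbb F_p[X\times\mathbb N]$ is the vector space with basis $X\times\mathbb N$. A permutation $g$ of $X$ acts linearly on this space by $(x,k)\mapsto(gx,k)$. Define actions of $\operatorname{Sym}(X)$ on the sets $Y_p(X)$ by
$$Y_1(g)=g,\qquad Y_p(g)(w_1,w_2,w_3)=(gw_1,w_2,w_3)\quad(p=2,3).$$
An inclusion $X\subseteq X'$ gives an inclusion $Y_p(X)\subseteq Y_p(X')$. For each $y\in Y_p(X)$ there is a smallest $X_0\subseteq X$ with $y\in Y_p(X_0)$. This set is finite, and we call it the *support* of $y$.

Define an increasing sequence of countable sets by $\Omega_0=A$ and
$$\Omega_{n+1}=A\sqcup\{(p,k,y): p\in\{1,2,3\},\ k\in\mathbb Z,\ y\in Y_p(\Omega_n)\},$$
where the triples are formal symbols. Since supports are finite, the union $\Omega=\bigcup_n\Omega_n$ satisfies
$$\Omega=A\sqcup\bigsqcup_{p=1}^3\{p\}\times\mathbb Z\times Y_p(\Omega).$$
Extend $\ell$ recursively: let $\ell(y)$ be the maximum of $\ell$ on the support of $y$, or $0$ if the support is empty, and put $\ell(p,k,y)=\ell(y)$.

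A permutation $g$ of a set equipped with $\ell$ is *bounded* if
$$\|g\|=\sup_x|\ell(gx)-\ell(x)|<\infty .$$
The bounded permutations form a group, and $\|Y_p(g)\|\le\|g\|$.

By $(*)$, we may fix $\ell$-preserving injections $e_p\colon Y_p(\Omega)\to A_p$ for $p=1,2,3$. They define homomorphisms
$$\theta_p\colon\operatorname{Sym}(\Omega)\to\operatorname{Sym}(A)\le\operatorname{Sym}(\Omega),\qquad\theta_p(g)=(e_p)_*Y_p(g).$$

**Lemma 3.1.** *Let $B_0$ be a finite set of bounded permutations of $A$. There is a finitely generated group $\Gamma$ of bounded permutations of $\Omega$ such that*
$$B_0\subseteq\Gamma,\qquad\operatorname{FSym}(\Omega)\le\Gamma,\qquad\theta_p(\Gamma)\le\Gamma\quad(p=1,2,3).$$

*Proof.* Regard $A$ as a finitely generated group. For each generator $a$, add to $B_0$ the left translation by $a$ and the transposition $(1\ a)$. These are bounded. Now $\langle B_0\rangle$ contains the transposition along each edge of a Cayley graph of $A$, so it contains $\operatorname{FSym}(A)$.

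For $b\in\operatorname{Sym}(A)$, define $\hat b\in\operatorname{Sym}(\Omega)$ by $\hat b|_A=b$ and
$$\hat b(p,k,y)=\begin{cases}(p,k,Y_p(\hat b)y)&k\ge0,\\ (p,k,y)&k<0.\end{cases}$$
By induction on $n$, this formula defines compatible permutations of the sets $\Omega_n$. The same induction gives $\|\hat b\|=\|b\|$.

For $J\subseteq\{1,2,3\}\times\mathbb Z$ and $g\in\operatorname{Sym}(\Omega)$, let $g_J$ send $(p,k,y)$ to $(p,k,Y_p(g)y)$ when $(p,k)\in J$, and fix all other points. With $J_0=\{1,2,3\}\times\mathbb N$, we have
$$\hat b=b\,(\hat b)_{J_0}.\tag{2}$$

Let $\pi$ be a permutation of $\{1,2,3\}\times\mathbb Z$ preserving first coordinates. It acts on $\Omega$ by fixing $A$ and sending $(p,k,y)$ to $(\pi(p,k),y)$. Then $\pi g_J\pi^{-1}=g_{\pi J}$. If $\pi J_0\subseteq J_0$, equation (2) gives
$$\hat b\,(\pi\hat b\pi^{-1})^{-1}=(\hat b)_{J_0\setminus\pi J_0}.\tag{3}$$

For $p=1,2,3$, let $\pi_p$ be the shift $k\mapsto k+1$ on $\{p\}\times\mathbb Z$, fixing the other two copies of $\mathbb Z$. Choose $\pi_4$ and $\pi_5$, preserving first coordinates, such that
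$$\pi_4J_0=\{1,2,3\}\times2\mathbb N,\qquad\pi_5(J_0\setminus\pi_4J_0)=J_0 .$$
Let $r_p$ be the involution that exchanges $(p,0,y)$ with $e_p(y)$ for all $y\in Y_p(\Omega)$ and fixes everything else. Put
$$\Pi=\{\pi_1,\dots,\pi_5,r_1,r_2,r_3\},\qquad B=B_0\cup\theta_1(\Pi)\cup\theta_2(\Pi)\cup\theta_3(\Pi).$$
The elements of $\Pi$ preserve $\ell$, so $B$ is a finite set of bounded permutations of $A$. Define
$$\Gamma=\langle\,\Pi\cup\{\hat b:b\in B\}\,\rangle .$$
This is a finitely generated group of bounded permutations.

Let $b\in B$. Apply (3) with $\pi_4$ and conjugate by $\pi_5$. This shows that $(\hat b)_{J_0}\in\Gamma$, so $b\in\Gamma$ by (2). Hence $B_0\subseteq\Gamma$ and $\theta_p(\Pi)\subseteq\Gamma$.

For $p\le 3$, equation (3) with $\pi_p$ shows that $(\hat b)_{\{(p,0)\}}\in\Gamma$. Its conjugate by $r_p$ is $\theta_p(\hat b)$. Thus $\theta_p$ sends every generator of $\Gamma$ into $\Gamma$.

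Finally, let $\omega=(p,k,y)\in\Omega\setminus A$ and $a\in A_0$. The element $r_p\pi_p^{-k}$ fixes $a$ and moves $\omega$ into $A$. Since $\operatorname{FSym}(A)\le\Gamma$, the transposition $(a\ \omega)$ lies in $\Gamma$. Hence $\operatorname{FSym}(\Omega)\le\Gamma$. ∎

## 4. Proof of Theorem C

### 4.1. The construction

Write $e=e_1\colon\Omega\to A_1$ and $\iota=\theta_1=e_*$. Put
$$D=\Omega\setminus e(\Omega),\qquad S=\Omega\sqcup(D\times\{1,2,\dots\}),\qquad\ell(d,k)=\ell(d).$$
Define an $\ell$-preserving permutation $t$ of $S$ by
$$t|_\Omega=e,\qquad t(d,1)=d,\qquad t(d,k+1)=(d,k)\quad(k\ge1).$$
Then $tgt^{-1}=\iota(g)$ for every $g\in\operatorname{Sym}(\Omega)$.

Let $B_0$ consist of the following permutations of $A$.

**(a)** The left translations by a finite generating set of $H$.

**(b)** For $p=2,3$, all elements of the finite group $U_p=(e_p)_*SL_3(\mathbb F_p)$. Here matrices act on the three factors of $Y_p(\Omega)$ in the usual way. This action preserves supports, so it preserves $\ell$.

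**(c)** For $p=2,3$, the *rope element* $s_p$, defined as follows. For $k\in\mathbb Z$, define $f_k\colon\Omega\to A$ by
$$f_k(\omega)=\begin{cases}e_p\big((\omega,k),0,0\big)&k\ge0,\\ e(\omega)&k=-1,\\ e_p\big(0,0,(\omega,-k)\big)&k\le-2.\end{cases}$$
These are $\ell$-preserving injections with disjoint images. Let $s_p$ send $f_k(\omega)$ to $f_{k-1}(\omega)$ for all $k$ and $\omega$, and fix all other points.

**(d)** The permutation $\eta_*t$, where $\eta\colon S\to A$ is an $\ell$-preserving injection that extends $e$ and maps $S\setminus\Omega$ into $A_4$. Such an injection exists by $(*)$.

**(e)** The infinite cycle $c=(\dots,e(d_1),e(d_0),d_0,d_1,\dots)$, where $d_i=(1_H,i,0)\in A_0\subseteq D$.

All these permutations are bounded. Let $\Gamma$ be given by Lemma 3.1, and put
$$E=\langle\Gamma,t\rangle\le\operatorname{Sym}(S).$$
Every finite subset of $S$ is carried into $\Omega$ by a power of $t$. Hence $\operatorname{FSym}(S)\le E$.

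### 4.2. The rope relations

**Lemma 4.1.** *The endomorphism $\iota\colon\Gamma\to\Gamma$ is negligible.*

*Proof.* Fix $p\in\{2,3\}$. For $g\in\Gamma$ and $i\in\{1,2,3\}$, let $\lambda_i(g)$ be the action of $g$ on the $i$-th factor of $Y_p(\Omega)$, transported to $A$ by $e_p$. Then $\lambda_1=\theta_p$, and the $\lambda_i$ are conjugate to one another by the cyclic permutation matrices in $U_p$. So they are endomorphisms of $\Gamma$, and their images commute pairwise. Put $a_i=[\lambda_i]\in\mathcal D(\Gamma,\Gamma)$.

*Step 1: $pa_1=pa_2$.* Let $u_{ij}\in U_p$ be the elementary matrix that adds the $j$-th factor to the $i$-th. If $\{i,j,k\}=\{1,2,3\}$, then $u_{ij}$ commutes with $\lambda_k(g)$ and with $\lambda_i(g)\lambda_j(g)$ for all $g$. Hence $u_{ij}$ fixes $a_k$ and $a_i+a_j$. We may therefore set
$$\delta=(u_{12}-1)a_1=-(u_{12}-1)a_2 .$$
Both $u_{32}$ and $u_{13}$ commute with $u_{12}$. The first fixes $a_1$ and the second fixes $a_2$, so both fix $\delta$. Hence so does their commutator $u_{12}=[u_{13},u_{32}]$. It follows that
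$$p\delta=(1+u_{12}+\dots+u_{12}^{p-1})\delta=(u_{12}^p-1)a_1=0 .$$
Thus $u_{12}$ fixes $pa_1$, $pa_2$ and $pa_3$. By symmetry, so does every $u_{ij}$. These matrices generate $U_p$, which contains an element carrying $a_1$ to $a_2$. So $pa_1=pa_2$.

*Step 2: the rope relations.* Let $T=\bigcup_kf_k(\Omega)$, the set of points moved by $s_p$. The permutation $\lambda_2(g)$ fixes $T$ pointwise. The permutation $\lambda_1(g)$ preserves each $f_k(\Omega)$. It acts there as $(f_k)_*g$ if $k\ge0$, and trivially if $k<0$. Conjugation by $s_p$ therefore adds one more copy of $g$, on $f_{-1}(\Omega)=e(\Omega)$. So
$$s_p\lambda_1(g)s_p^{-1}=\lambda_1(g)\iota(g),\qquad s_p\lambda_2(g)s_p^{-1}=\lambda_2(g).$$
The images of $\lambda_1$ and $\iota$ are supported in the disjoint sets $A_p$ and $A_1$, so they commute. Hence $(s_p-1)a_1=[\iota]$ and $(s_p-1)a_2=0$. By Step 1,
$$p[\iota]=(s_p-1)pa_1=(s_p-1)pa_2=0 .$$
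This holds for both $p=2$ and $p=3$, so $[\iota]=0$. ∎

### 4.3. Finiteness

The ascending HNN extension of $\Gamma$ along $\iota$ maps onto $E$. Each of its elements has the form $t^{-a}\gamma t^b$ with $a,b\ge0$ and $\gamma\in\Gamma$. For $d\in D$ and large $k$, this element sends $(d,k)$ to $(d,k+a-b)$. If it acts trivially, then $a=b$, and hence $\gamma=1$. So $E$ is this HNN extension. In particular, $E$ maps onto $\mathbb Z$.

The injective homomorphism $\kappa=\eta_*\colon E\to\operatorname{Sym}(A)$ agrees with $\iota$ on $\Gamma$, and $\kappa(t)\in\Gamma$ by (d). So $\kappa(E)\le\Gamma$. By Lemma 4.1 and Proposition 2.2, $E$ is of type $FP_\infty$. This proves part 1.

### 4.4. Distortion

By (a), the action of $H$ on $A$ by left translations embeds $H$ in $E$. Fix a finite generating set of $E$. Its elements are bounded, say $\|g\|\le N$ for each of them. An element $h\in H$ sends $(1_H,0,0)$ to $(h,0,0)$, so
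$$|h|\le\|h\|\le N|h|_E .$$
The reverse inequality, up to a constant, holds for every homomorphism of finitely generated groups. This proves part 2.

### 4.5. Stabilizers

The argument is modelled on the behaviour of Houghton's groups. Let $\mathcal N$ be the group of bijections between cofinite subsets of $S$, where two bijections are identified if they agree on a cofinite set. The kernel of $\operatorname{Sym}(S)\to\mathcal N$ is $\operatorname{FSym}(S)\le E$. So $E$ is the full preimage of its image $\bar E\le\mathcal N$.

Put $x_i=(d_i,1)\in S\setminus\Omega$ for $i\ge0$. Let $\sigma\colon S\to S\setminus\{x_0\}$ be the bijection that sends $x_i$ to $x_{i+1}$ and fixes all other points. We show that $\sigma$ normalizes $\bar E$ in $\mathcal N$.

It centralizes the image of $\Gamma$, because $\Gamma$ is supported on $\Omega$. The element $\sigma_1=t\sigma t^{-1}$ shifts the points $d_i$, so it commutes with $\sigma$. The cycle
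$$t^{-1}ct=(\dots,d_1,d_0,x_0,x_1,\dots)\in E$$
represents $\sigma\sigma_1^{-1}$. Hence both
$$\sigma t\sigma^{-1}=(\sigma\sigma_1^{-1})\,t\qquad\text{and}\qquad\sigma^{-1}t\sigma=(\sigma\sigma_1^{-1})^{-1}t$$
lie in $\bar E$. So $\sigma$ normalizes $\bar E$.

The map $g\mapsto\sigma^{-1}g\sigma$ is an isomorphism from the stabilizer of $x_0$ in $\operatorname{Sym}(S)$ onto $\operatorname{Sym}(S)$. By what we have shown, it carries $E_{x_0}$ onto $E$. Thus the permutation groups $(E_{x_0},S\setminus\{x_0\})$ and $(E,S)$ are isomorphic. Since $E$ is transitive, part 3 follows by induction on the size of the finite subset. This completes the proof of Theorem C. ∎

## 5. Proof of Theorem A

Let $S$ be a countable set. A group $G\le\operatorname{Sym}(S)$ is *oligomorphic* if it has finitely many orbits on $k$-element subsets for every $k$. Belk and Zaremsky [BZ] associate to any $G\le\operatorname{Sym}(S)$ a *twisted Brin–Thompson group* $SV_G\ge G$. We use the following results of theirs.

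* **(BZ1)** $SV_G$ is simple [BZ, Theorem 3.4]. If $G$ is finitely generated and has finitely many orbits on $S$, then $SV_G$ is finitely generated and $G$ is a quasi-retract of it. In particular, $G$ is quasi-isometrically embedded [BZ, Theorems A and B].
* **(BZ2)** $SV_G$ acts on a contractible simplicial complex $\mathcal X$, filtered by invariant subcomplexes $\mathcal X_m$. For every $n$, the complex $\mathcal X_m$ is $(n-1)$-connected for all large $m$ [BZ, Section 5 and Proposition 7.9]; see also [Z], where this consequence is recorded. If $G$ is oligomorphic, each $\mathcal X_m$ has finitely many orbits of simplices [BZ, Proposition 6.7].
* **(BZ3)** Each simplex stabilizer is commensurable with a finite direct product of stabilizers in $G$ of finite, possibly empty, subsets of $S$ [BZ, Proposition 6.5].
* **(BZ4)** If $G$ is oligomorphic and the stabilizer of every finite subset, including the empty set, is of type $F_n$, then $SV_G$ is of type $F_n$ [BZ, Theorem D].

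The pointwise stabilizer $G_{(\Sigma)}$ of a finite set $\Sigma$ has finite index in its setwise stabilizer, so either may be used in these statements. The homological version of (BZ4) follows from (BZ2) and (BZ3).

**Proposition 5.1.** *Let $G\le\operatorname{Sym}(S)$ be oligomorphic, and let $n\le\infty$. If $G_{(\Sigma)}$ is of type $FP_n(R)$ for every finite $\Sigma\subseteq S$, including $\Sigma=\emptyset$, then $SV_G$ is of type $FP_n(R)$.*

*Proof.* It suffices to treat finite $n$. Type $FP_n(R)$ is preserved by finite direct products and by commensurability. So by (BZ3), all simplex stabilizers are of type $FP_n(R)$.

By (BZ2), choose $m$ such that $\mathcal X_m$ is $(n-1)$-connected. Then
$$C_n(\mathcal X_m;R)\to\dots\to C_0(\mathcal X_m;R)\to R\to0$$
is exact. Each chain module is a finite direct sum of modules induced from the orientation modules of simplex stabilizers, so it is of type $FP_n$ over $R[SV_G]$. By dimension shifting, so is $R$; compare [Br, Proposition 1.1]. ∎

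*Proof of Theorem A.* Every countable group embeds in a finitely generated group [HNN], so assume that $H$ is finitely generated. Let $E\le\operatorname{Sym}(S)$ be given by Theorem C. It is oligomorphic because it contains $\operatorname{FSym}(S)$, and every $E_{(\Sigma)}\cong E$ is of type $FP_\infty$. By (BZ1) and Proposition 5.1, $SV_E$ is a simple group of type $FP_\infty$. Both inclusions $H\le E\le SV_E$ are quasi-isometric embeddings. ∎

## 6. Proof of Theorem B

An action is *highly transitive* if it is transitive on ordered $k$-tuples of distinct points for every $k$. We use three further results.

* **(Q)** The properties $F_n$ and $FP_n(R)$ pass to quasi-retracts [A]. The proof is the same for every $R$. By Brown's criterion [Br], $FP_n(R)$ means that the reduced $R$-homology of the Rips complexes is essentially trivial in degrees below $n$, and quasi-retracts inherit this condition.
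* **(W)** Let $L$ be of type $FP_\infty$ with infinite abelianization. Let $Q$ act oligomorphically on a nonempty set $X$, with $Q_{(\Sigma)}$ of type $FP_\infty$ for every finite $\Sigma$, including $\emptyset$. Then the restricted wreath product $L\wr_XQ$ is of type $FP_\infty$ [BCK]. If moreover $L$ and $Q$ are finitely presented, then so is $L\wr_XQ$ [C], and hence it is of type $F_\infty$.
* **(O)** Every finitely generated group with solvable word problem embeds in a highly transitive group $E\le\operatorname{Sym}(S)$, with $S$ countably infinite, such that $E$ and all pointwise stabilizers of finite sets are of type $F_\infty$. The group $E$ is an ascending HNN extension, so it maps onto $\mathbb Z$. This is the action constructed in [O2]; see its Sections 1.1, 1.2 and 4.

*Proof of part 1.* Let $H\le E\le\operatorname{Sym}(S)$ be given by Theorem C. We use only that $S$ is countably infinite, that $E$ is highly transitive and maps onto $\mathbb Z$, and that every $E_{(\Sigma)}$ is of type $FP_\infty$.

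The restricted wreath product $W=E\wr_SE$ acts faithfully on $S'=S\times S$. The top group permutes the fibres $\{s\}\times S$, and the $s$-th base factor acts on the $s$-th fibre. This action is transitive. It is also oligomorphic, because the orbit of a finite set is determined by the multiset of sizes of its intersections with the fibres.

Let $H$ act on $S'$ by $h(s,x)=(s,hx)$. This action commutes with the top group and normalizes each base factor, so it normalizes $W$. An element of $W$ that preserves every fibre acts nontrivially on only finitely many of them, so $W\cap H=1$. We obtain a transitive oligomorphic group
$$G=W\rtimes H\le\operatorname{Sym}(S').$$

Let $\Sigma\subseteq S'$ be finite. Write $\Sigma=\bigsqcup_{s\in T}\{s\}\times\Sigma_s$, with $T$ finite and each $\Sigma_s$ nonempty. Then
$$W_{(\Sigma)}\cong\prod_{s\in T}E_{(\Sigma_s)}\times\big(E\wr_{S\setminus T}E_{(T)}\big),$$
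which is of type $FP_\infty$ by (W).

Given $h\in H$, let $w\in W$ act as $h^{-1}$ on the fibres over $T$ and trivially elsewhere. Then $wh$ fixes $\Sigma$ pointwise. So there is an exact sequence
$$1\to W_{(\Sigma)}\to G_{(\Sigma)}\to H\to1.\tag{4}$$
Taking $\Sigma=\emptyset$ shows that $G$ is finitely generated.

Put $\Lambda=S'V_G$. By (BZ1), $\Lambda$ is finitely generated and simple, and $G$ is a quasi-retract of it. Since $H$ is a retract of $G$, it is a quasi-retract of $\Lambda$.

If $H$ is of type $FP_n(R)$, then so is every $G_{(\Sigma)}$ by (4), and so is $\Lambda$ by Proposition 5.1. The converse follows from (Q). ∎

*Proof of part 2.* Suppose first that $H$ is not finitely presented. By (Q), neither is the group $\Lambda$ of part 1. Both groups are then of type $F_1$ and not of type $F_2$, so they have the same finiteness properties.

Suppose next that $H$ has solvable word problem. Repeat the proof of part 1 with the group $E$ from (O). By (W), every $W_{(\Sigma)}$ is now of type $F_\infty$. If $H$ is of type $F_n$, then so is every $G_{(\Sigma)}$ by (4), and so is $\Lambda$ by (BZ4). The converse again follows from (Q).

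In the remaining case, $H$ is finitely presented and has unsolvable word problem. A simple overgroup with the same finiteness properties would be finitely presented. It would then have solvable word problem [BH], and so would $H$, a contradiction. ∎
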